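\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{conjecture}[proposition]{Conjecture}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{construction}[proposition]{Construction}
\newtheorem{notation}[proposition]{Notation}
\newtheorem{assumption}[proposition]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
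\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\ol}{\overline}
\newcommand{\be}{\mathbf e}
\newcommand{\te}{\mathtt e}
\newcommand{\tU}{\mathtt U}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Dist}{Dist}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lm}{lm}

\begin{document}

\title{Dimension and flatness for big parabolic ordinary eigenvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
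We consider a definite unitary group and a parabolic subgroup at a set of split $p$-adic places. We show that the Hecke algebra of the corresponding ordinary $p$-adic automorphic forms has pure relative dimension equal to the dimension of a Borel subgroup of the Levi factor, as predicted by Loeffler. The prime $p$, its ramification, the parabolic subgroup and the residual Galois representation are arbitrary. We also extend Hida's finiteness and flatness over the weight space to this setting, and show that every point of the eigenvariety carries an eigenform.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hida \cite{Hid86} discovered that ordinary modular forms move in families that are finite and flat over a space of weights. The same holds for forms on a definite unitary group that are ordinary for a Borel subgroup \cite{Ger19}, and this determines the dimension of their Hecke algebra. At the other extreme, one may impose no condition at $p$. The Hecke algebra is then larger than the space of weights, as Gouv\^ea and Mazur \cite{GM98} showed for $\GL_2$, and its dimension is the subject of a conjecture of Calegari and Emerton \cite{CE12,Eme14}. In his study of $p$-adic $L$-functions over deformation spaces, Loeffler \cite{Loe23} considered the intermediate objects. He attached a \emph{big eigenvariety} to the ordinary part \cite{Eme10} of completed cohomology for any parabolic subgroup, and predicted that it has the dimension of a Borel subgroup of the Levi factor.

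In this article, we prove this prediction for definite unitary groups at split places. We do so by finding, inside the Hecke algebra, a power series ring that takes over the role of Hida's weight algebra.

We fix the following data:
\begin{itemize}
\item a CM extension $F/F^+$ with $F^+\neq\Q$, and the unitary group $G$ of a totally definite hermitian space of rank $n$ over $F$;
\item a prime $p$ and a nonempty set $\Sigma$ of $p$-adic places of $F^+$ that split in $F$, with a place of $F$ above each of them, so that $G_\Sigma\coloneqq\prod_{v\in\Sigma}G(F^+_v)$ is identified with $\prod_{v\in\Sigma}\GL_n(F^+_v)$;
\item a block upper triangular parabolic subgroup $P=MN$ of $G_\Sigma$, with $M=\prod_{v}\prod_i\GL_{n_{v,i}}(F^+_v)$;
\item a neat level away from $\Sigma$, and an algebraic weight at the $p$-adic places outside $\Sigma$, if there are any;
\item a sufficiently large finite extension $E$ of $\Q_p$, with ring of integers $\cO$.
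\end{itemize}
Let $\cC_P^\ord$ be the module of $P$-ordinary $p$-adic automorphic forms for these data; see \S\ref{ss:ordinary}. Its dual $\cD_P$ is finite free over the Iwasawa algebra $\Lambda$ of a small open subgroup of $M$. Let $\T_P\subseteq\End_\Lambda(\cD_P)$ be the closed $\cO$-subalgebra generated by the spherical Hecke operators. The big eigenvariety is $\Spec\T_P$. Put
\[
b\coloneqq\sum_{v,i}[F^+_v:\Q_p]\frac{n_{v,i}(n_{v,i}+1)}{2},\qquad
\nu\coloneqq\sum_{v,i}[F^+_v:\Q_p]\frac{n_{v,i}(n_{v,i}-1)}{2}.
\]
These are the dimensions over $\Q_p$ of a Borel subgroup and of the flag variety of $M$. In our setting, the prediction reads as follows.

\begin{conjecture}[\cite{Loe23}; \cite{CE12,Eme14} for $P=G_\Sigma$]\label{co:main}
Every irreducible component of $\Spec\T_P$ has dimension $1+b$.
\end{conjecture}

\begin{theorem}[Theorem \ref{th:main} and Proposition \ref{pr:ordinary}]\label{th:intro}
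Conjecture \ref{co:main} holds. More precisely, every maximal ideal $\fm$ of $\T_P$ admits a subring $S=\cO[[x_1,\dots,x_b]]$ of $\T_{P,\fm}$ with the following properties.
\begin{enumerate}
\item $\T_{P,\fm}$ is finite and torsion free over $S$, and $\cD_{P,\fm}$ is faithfully flat over $S$.
\item Every $\Lambda$-linear endomorphism of $\cD_{P,\fm}$ that commutes with $\T_{P,\fm}$ is integral over $S$.
\item Every continuous homomorphism of $\cO$-algebras from $\T_{P,\fm}$ to a finite extension $E'$ of $E$ is the system of eigenvalues of a nonzero element of $\cC_P^\ord\otimes_\cO E'$.
\item The Gelfand--Kirillov dimension of $\cD_P/\fm\cD_P$ is $\nu$.
\end{enumerate}
\end{theorem}

The ideal $\fm$ may be Eisenstein, and $p$ may be $2$ or ramified in $F^+$. By (2), the conjecture remains true if one adds to $\T_P$ the $U_p$-operators and the diamond operators coming from the center of $M$. Comparing $P$ with $G_\Sigma$, we also see that the $P$-ordinary locus has pure codimension $\dim_{\Q_p}N$ in $\Spec\T_{G_\Sigma}$.

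\begin{remark}
We compare Theorem \ref{th:intro} with earlier work.
\begin{enumerate}
\item When $P$ is a Borel subgroup, the theorem belongs to Hida theory. When $P=G_\Sigma$, lower bounds for the dimension come from the infinite fern \cite{GM98,Che11,HMS22} and upper bounds from the vanishing of adjoint Selmer groups \cite{NT23}. Both methods need hypotheses on the Galois representations.
\item For blocks $\GL_2(\Q_p)$, one can use the $p$-adic Langlands correspondence; see \cite{BD20,Din22} for parabolic ordinary families, and \cite[Theorem 3.6.1]{Pan22} and \cite[Theorem 3.4.3]{Zha25} for quaternion algebras. Modular forms at $p=2$ are treated in \cite{OAI26}.
\item Gee and Newton \cite{GN22} showed that a bound such as (4) implies flatness. For $\GL_2$ over an unramified field and generic $\fm$, the bound is the main result of \cite{BHHMS}. Dospinescu, Pa\v{s}k\=unas and Schraen \cite{DPS23} asked whether it holds for all admissible Banach representations with an infinitesimal character, and Sorgdrager \cite{Sor26} proved this for $\GL_2$ and its inner form when $p>2$.
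\end{enumerate}
We do not treat nonsplit places in $\Sigma$, or groups other than definite unitary groups.
\end{remark}

The proof has two steps. The first is the upper bound in (4). As in \cite{DPS25}, Sen theory relates the center of the enveloping algebra to analytic functions of the Hecke operators. We follow Sorgdrager's idea of taking symbols of central elements at a sequence of radii, and carry it out over the Hecke algebra. This places the characteristic variety of $\cD_P/\fm\cD_P$ inside a variety of chains of nilpotent pencils, closed up by Frobenius. We bound that variety in the appendix, by combining Lang's map with the isotropy of the global nilpotent cone of the projective line. The bound produces a regular sequence $x_1,\dots,x_b$. In the second step, we show that $\T_{P,\fm}$ has finite rank over $S$ by counting classical eigenforms of bounded weight. The comparison of an Iwasawa algebra with algebraic representations of bounded weight is familiar from \cite{Mar12,Fu24}.

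\section{Some preliminaries}\label{ss:prelim}

In this section, we set up filtrations on Iwasawa algebras, and state the main theorem in a form that does not mention automorphic forms.

\begin{notation}
Let $\varpi$ be a uniformizer of $\cO$ and $k$ the residue field. Normalize the valuation by $\val(p)=1$.
\begin{itemize}
\item $A=\prod_i\Mat_{n_i}(\cO_{K_i})$ is a finite product, where each $K_i$ is a finite extension of $\Q_p$ whose embeddings into $\ol E$ all land in $E$. Put $M\coloneqq A[1/p]^\times$, $H_j\coloneqq1+p^jA$ and $H\coloneqq H_2$.
\item $d\coloneqq\dim_{\Q_p}M$, $\nu\coloneqq\sum_i[K_i:\Q_p]n_i(n_i-1)/2$ and $b\coloneqq d-\nu$. The absolute rank of $M$, as a group over $\Q_p$, is $b-\nu$.
\item $\Lambda\coloneqq\cO[[H]]$, $\Omega\coloneqq k[[H]]$, and $\fn$ is the maximal ideal of $\Omega$. Modules over these rings are right modules, while representations are on the left.
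\item An \emph{algebraic representation} is a representation over $E$ of the $\Q_p$-group in question.
\item $\cZ$ is the center of the enveloping algebra of $\Lie(M)\otimes_{\Q_p}E$.
\item $\cA_g\subseteq E[[y_1,\dots,y_g]]$ is the ring of series that converge on the open unit polydisc.
\end{itemize}
\end{notation}

The group $H$ is uniform, and $H_{j+2}$ is the set of its $p^j$-th powers.

\begin{construction}\label{co:basis}
Consider a factor $\Mat_n(\cO_K)$ of $A$. Let $e$ and $f$ be the ramification index and the residue degree of $K$, and $K_0$ its maximal unramified subfield. Choose a uniformizer $\pi$ of $K$ and a $\Z_p$-basis $\omega_1,\dots,\omega_f$ of $\cO_{K_0}$. For $0\leq q<e$, $1\leq l\leq f$ and a matrix unit $E_{uu'}$, put
\[
z_{q,l,u,u'}\coloneqq\exp(p^2\omega_l\pi^qE_{uu'})-1\in\Lambda,
\]
and give this element the \emph{weight} $p^{q/e}$. Taking all factors together, we obtain elements $z_1,\dots,z_d$ of weights $w_1,\dots,w_d\in[1,p)$. Every element of $\Lambda$ is uniquely a series $\sum_\beta c_\beta z^\beta$ with $c_\beta\in\cO$, where $z^\beta=z_1^{\beta_1}\cdots z_d^{\beta_d}$; see \cite[\S4]{ST03}. Put $w(\beta)\coloneqq\sum_iw_i\beta_i$.

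Let $B\coloneqq\Lambda[[y_1,\dots,y_g]]$, with central variables $y_i$. For $a>0$ and $0<s\leq1/2p$, define a function $v=v_{a,s}$ on $B$ by
\[
v\Big(\sum c_{\alpha,\beta}y^\alpha z^\beta\Big)\coloneqq\min_{\alpha,\beta}\big(\val(c_{\alpha,\beta})+a|\alpha|+s\,w(\beta)\big).
\]
\end{construction}

\begin{lemma}\label{le:valuation}
The function $v$ is a valuation on $B$. Its graded ring is the commutative polynomial ring $k[\varepsilon,Y,Z]$ on the symbols $\varepsilon$, $Y_i$, $Z_i$ of $\varpi$, $y_i$, $z_i$.
\end{lemma}

\begin{proof}
It is enough to treat $B=\Lambda$. Let $\mathrm F^\lambda$ be the closed span of all products $cz_{i_1}\cdots z_{i_r}$, in any order, with $\val(c)+s(w_{i_1}+\dots+w_{i_r})\geq\lambda$. This is a ring filtration. Commutators in $H$ lie in $H_4$, so $z_iz_j-z_jz_i$ is a multiple of $h^{p^2}-1$ for some $h\in H$. Now
\[
h^{p^2}-1\in(h-1)^{p^2}+p\Lambda\subseteq\mathrm F^{2ps},
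\]
and $2ps>s(w_i+w_j)$. Hence there is $\eta>0$ such that reordering a product of the above form changes it by an element of $\mathrm F^{\lambda+\eta}$. Iterating and passing to the limit, we get $\mathrm F^\lambda=\{v\geq\lambda\}$. The graded ring is commutative, and it is a polynomial ring because expansions are unique. As it is a domain, $v$ is a valuation.
\end{proof}

Let $B_v$ be the completion of $B[1/p]$ for $v$. Its graded ring is $k[\varepsilon^{\pm1},Y,Z]$. If $v(f)\geq\lambda$, we write $[f]_\lambda$ for the class of $f$ in degree $\lambda$. The algebra $\Dist(H)$ of $E$-valued locally analytic distributions on $H$ consists of the series $\sum c_\beta z^\beta$ that converge on the open unit polydisc \cite[\S4]{ST03}. It contains the enveloping algebra, the element $p^2\omega_l\pi^qE_{uu'}$ of $\Lie(M)$ being $\log(1+z_{q,l,u,u'})$. Both $\Dist(H)$ and $\cA_g$ are subrings of $B_v$.

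For a finitely generated $\Omega$-module $Q$, the \emph{Gelfand--Kirillov dimension} $\dim Q$ is the degree of growth of $j\mapsto\dim_kQ/Q\fn^j$. We use the following standard facts \cite{Ven02,AB06}.
\begin{description}
\item[(D1)] The modules of dimension at most $\delta$ form a Serre subcategory. Modulo those of dimension less than $\delta$, they have finite length, since multiplicity is additive.
\item[(D2)] $\Ext^j_\Omega(Q,\Omega)=0$ for $j<d-\dim Q$.
\end{description}
The weights $w(\beta)$ define a filtration on $\Omega$ with graded ring $k[Z]$. For a quotient $Q$ of $\Omega^m$, we write $\gr Q$ for the graded module of the quotient filtration. Since $1\leq w_i<p$, this filtration has the same degree of growth as the $\fn$-adic one. So $\dim Q$ is the dimension of the support of $\gr Q$ in $\Spec k[Z]$.

\begin{definition}
A \emph{Hecke module} is a pair $(D,T)$, where $D=\Lambda^m$ with $m\geq1$, and $T\subseteq\End_\Lambda(D)=\Mat_m(\Lambda)$ is the image of a continuous homomorphism of $\cO$-algebras from some $\cO[[y_1,\dots,y_g]]$. We denote by $t_i$ the image of $y_i$, by $\fm=(\varpi,t_1,\dots,t_g)$ the maximal ideal of $T$, and by $\be_1,\dots,\be_m$ the standard basis of $D$.
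\end{definition}

Some power of $t_i$ has entries in the maximal ideal of $\Lambda$. So $v(t^\alpha)$ grows at least linearly with $|\alpha|$, and $\phi(t)\in\Mat_m(\Dist(H))$ is defined for every $\phi\in\cA_g$. For an irreducible algebraic representation $V$ of $M$, the ring $T$ acts on $D\otimes_\Lambda V=V^m$, and $\zeta\in\cZ$ acts on $V$ by a scalar $\zeta(V)$.

\begin{assumption}\label{as:hecke}
There is a set $\cV$ of irreducible algebraic representations of $M$ with the following properties.
\begin{description}
\item[(H1)] There is an algebraic character $\chi$ of $M$ such that, for every irreducible algebraic $V$, we have $V\otimes\chi^j\in\cV$ for all large $j$.
\item[(H2)] $T$ acts semisimply on $V^m$ for every $V\in\cV$.
\item[(H3)] For every $\zeta\in\cZ$, there is a monic polynomial $\Phi_\zeta(y;X)\in\cA_g[X]$ such that $\Phi_\zeta(\theta(t);\zeta(V))=0$ for every $V\in\cV$ and every system of eigenvalues $\theta\colon T\to\ol E$ on $V^m$.
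\end{description}
\end{assumption}

\begin{theorem}\label{th:main}
Let $(D,T)$ be a Hecke module that satisfies Assumption \ref{as:hecke}. There are $x_1,\dots,x_b\in\fm$ such that, with $S\coloneqq\cO[[x_1,\dots,x_b]]$ the formal power series ring on them,
\begin{enumerate}
\item $D$ is a nonempty direct product of copies of $S$; in particular, it is faithfully flat over $S$;
\item $T[u]$ is finite and torsion free over $S$ for every $u\in\End_\Lambda(D)$ that commutes with $T$; in particular, $T$ has pure dimension $1+b$;
\item $D\otimes_T\kappa(\fp)\neq0$ for every prime $\fp$ of $T$, with residue field $\kappa(\fp)$;
\item $\dim D/\fm D=\nu$.
\end{enumerate}
\end{theorem}

The theorem will be proved in \S\ref{ss:proof}. We record here a density argument from \cite{DPS25}.

\begin{lemma}\label{le:density}
Assume (H1).
\begin{enumerate}
\item An element of $\Dist(H)$ that acts by zero on every $V\in\cV$ is zero.
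\item If (H2) and (H3) hold as well, then $\Phi_\zeta(t;\zeta)=0$ in $\Mat_m(\Dist(H))$ for every $\zeta\in\cZ$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $\psi$ be a matrix coefficient of an irreducible algebraic representation. The distribution kills $\psi\chi^{p^j}$ for large $j$. In the coordinates $(h-1)/p^2\in A\simeq\Z_p^d$, the function $\chi$ is rigid analytic and congruent to $1$ modulo $p^2$. So $\chi^{p^j}$ tends to $1$ for the Gauss norm, and the distribution kills $\psi$. Hence it kills all polynomials in these coordinates, which are dense in the locally analytic functions \cite{Ami64}.

For (2), the matrix $\Phi_\zeta(t;\zeta)$ acts on the $\theta$-eigenspace of $V^m\otimes\ol E$ by $\Phi_\zeta(\theta(t);\zeta(V))=0$. These eigenspaces span, so (1) applies to every entry of the matrix.
\end{proof}

\section{Parabolic ordinary forms and their Hecke algebra}\label{ss:ordinary}

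In this section, we define the objects in the introduction and verify Assumption \ref{as:hecke} for them. We take for $A$ the ring of integral block diagonal matrices, so that $M$ is the Levi factor of $P$.

Put $K_\Sigma\coloneqq\prod_{v\in\Sigma}\GL_n(\cO_{F^+_v})$. Let $U^\Sigma$ be a neat compact open subgroup of $G(\mathbb A_{F^+}^{\infty,\Sigma})$, and $L$ a $U^\Sigma$-stable lattice in an irreducible algebraic representation of $\prod_{v\mid p,\,v\notin\Sigma}G(F^+_v)$. Let $\cC$ be the module of continuous functions
\[
\phi\colon G(F^+)\backslash G(\mathbb A_{F^+}^\infty)\to L,\qquad \phi(gu)=u^{-1}\phi(g)\text{ for }u\in U^\Sigma.
\]
The group $G_\Sigma$ acts on $\cC$ by right translation. By neatness, $\cC$ is a finite direct sum of copies of the module of continuous functions $C(K_\Sigma,\cO)$ as a representation of $K_\Sigma$.

\begin{construction}
We recall Hida's ordinary projector. Let $\ol N$ be the unipotent subgroup opposite to $N$. For $c\geq0$, denote by $N_c\subseteq N$ and $\ol N_c\subseteq\ol N$ the subgroups of integral matrices that are congruent to $1$ modulo $p^c$. For $c\geq j\geq2$, we have the compact open subgroup $J_{j,c}\coloneqq N_0H_j\ol N_c$. Let $\delta$ be the central element of $M$ whose component at a place with $r$ blocks is the block scalar matrix $(p^{r-1},\dots,p,1)$. Then $\delta N_c\delta^{-1}\subseteq N_{c+1}$ and $\delta^{-1}\ol N_c\delta\subseteq\ol N_{c+1}$. The operator
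\[
\tU\coloneqq\sum_{x\in N_0/\delta N_0\delta^{-1}}x\delta
\]
acts on $N_0$-invariant vectors and commutes with $H$.

If $\phi$ is fixed by $J_{j,c+1}$, then $\delta\phi$ is fixed by the subgroup $(\delta N_0\delta^{-1})H_j\ol N_c$ of $J_{j,c}$, and $\tU\phi$ is its trace to $J_{j,c}$. So $\tU\phi$ is fixed by $J_{j,c}$. It follows that $\tU$ is locally finite on $(\cC/p^i)^{N_0}$ for every $i$, that $\te\coloneqq\lim_r\tU^{r!}$ is a well-defined idempotent, and that
\begin{equation}\label{eq:level}
\te(\cC/p^i)^{N_0H_j}=\te(\cC/p^i)^{J_{j,j}}.
\end{equation}
Since $\cC^{N_0}/p^i=(\cC/p^i)^{N_0}$, we may pass to the limit and put
\[
\cC_P^\ord\coloneqq\te\,\cC^{N_0},\qquad\cD_P\coloneqq\Hom_\cO(\cC_P^\ord,\cO).
\]
The operator $\tU$ is invertible on $\cC_P^\ord$, and $\cD_P$ is a compact right $\Lambda$-module. Fix a finite set of places that contains those above $p$, and those at which $F/F^+$ is ramified or $U^\Sigma$ is not hyperspecial. Define $\T_P$ to be the closed $\cO$-subalgebra of $\End_\Lambda(\cD_P)$ generated by the spherical Hecke operators at the split places outside this set.
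\end{construction}

Let $\cV$ be the set of irreducible algebraic representations of $M$ whose highest weight is dominant for $G_\Sigma$. They are the representations $W^N$, for $W$ an irreducible algebraic representation of $G_\Sigma$. Property (H1) holds, with $\chi$ a product of norms of determinants of the blocks, raised to strictly decreasing powers.

\begin{proposition}\label{pr:ordinary}
The $\Lambda$-module $\cD_P$ is finite free, and $\T_P$ is a finite product of local rings. Take $E$ so large that their residue fields equal $k$. Then for every maximal ideal $\fm$, the pair $(\cD_{P,\fm},\T_{P,\fm})$ is a Hecke module that satisfies Assumption \ref{as:hecke}.
\end{proposition}

For the proof, we need the following form of Hida's control theorem; compare \cite{Ger19,BD20}. Put $J\coloneqq J_{2,2}$.

\begin{lemma}\label{le:control}
Let $V=W^N$ belong to $\cV$. Every $H$-equivariant map $\phi\colon V\to\cC_P^\ord[1/p]$ extends to a $J$-equivariant map $W\to\cC[1/p]$.
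\end{lemma}

\begin{proof}
Let $W^\circ\subseteq W$ be the Weyl lattice, and put $V^\circ\coloneqq V\cap W^\circ$. As $V^\circ$ is a weight space for the center of $M$, there is a projection $\mathrm{pr}\colon W^\circ\to V^\circ$ that is $H$-equivariant and $\ol N_0$-invariant. Matrices congruent to $1$ modulo $p^j$ act trivially on $W^\circ/p^j$. We may assume that $\phi(V^\circ)\subseteq\cC_P^\ord$.

Take $j\geq2$. The reduction of $\tU^{-j}\phi$ modulo $p^j$ has values fixed by $H_j$, hence by $J_{j,j}$ in view of \eqref{eq:level}. Consider
\[
\psi\coloneqq\delta^j\circ\tU^{-j}\phi\circ\mathrm{pr}\colon W^\circ\to\cC/p^j.
\]
This map is equivariant for $H$. It is equivariant for $\delta^jN_0\delta^{-j}$, because this group acts trivially on $W^\circ/p^j$ and on the image. It is equivariant for $\ol N_2$, because $\delta^{-j}\ol N_2\delta^j\subseteq J_{j,j}$. The product of these three groups is $J\cap\delta^jJ\delta^{-j}$. Therefore the map
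\[
w\mapsto\sum_{x\in N_0/\delta^jN_0\delta^{-j}}x\,\psi(x^{-1}w)
\]
is $J$-equivariant. On $V^\circ$, it equals $\tU^j\tU^{-j}\phi=\phi$ modulo $p^j$. Since $\cC$ is a finite sum of copies of $C(J,\cO)$, it lifts to an element of the finitely generated $\cO$-module $\Hom_J(W^\circ,\cC)$. An accumulation point of these lifts, as $j\to\infty$, extends $\phi$.
\end{proof}

We also use three known results on Galois representations.
\begin{description}
\item[(R1)] The space $\Hom_J(W,\cC[1/p])$ is a space of classical automorphic forms, on which the spherical Hecke operators act semisimply. Each system of eigenvalues on it has an $n$-dimensional $p$-adic Galois representation of $F$, unramified outside our finite set of places, whose Frobenius polynomials at split places are the Hecke polynomials. At the chosen place above $v\in\Sigma$, its Hodge--Tate weights for $\sigma\colon F^+_v\to E$ are $\lambda_{\sigma,i}+n-i$ for $1\leq i\leq n$, where $\lambda$ is the highest weight of $W$. Here we have normalized the weights by a sign and a shift that do not depend on $W$. See \cite[Corollaire 5.3]{Lab11}, \cite{CH13} and \cite[\S7.2]{EGH13}.
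\item[(R2)] Continuous determinants of a profinite group glue to a continuous determinant over a closed subring of the product of their coefficient rings, if that subring is compact and contains the characteristic polynomials of a dense set of elements. A determinant over $k$ of the Galois group with restricted ramification in (R1) has a noetherian universal deformation ring \cite{Che14}.
\item[(R3)] For a continuous determinant of the Galois group of a $p$-adic field over a rigid analytic space, the coefficients of the Sen polynomials at the points are interpolated by analytic functions. See \cite{DPS25} for families of representations, and \cite{PQ25} for determinants.
\end{description}

\begin{proof}[Proof of Proposition \ref{pr:ordinary}]
By \eqref{eq:level}, the module $\cD_P\otimes_\Lambda\cO[H/H_j]$ is a direct summand of the dual of $\cC^{J_{j,j}}$. This dual is finite free over the local ring $\cO[H/H_j]$, as $H/H_j$ acts freely on $K_\Sigma/J_{j,j}$. So the summand is finite free as well. Its rank is that of $\cD_P\otimes_\Lambda\cO$, and does not depend on $j$. Passing to the limit, we see that $\cD_P$ is finite free over $\Lambda$.

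The elements of $\T_P$ that kill the finite module $\cD_P\otimes_\Lambda k$ form an open ideal of topologically nilpotent elements. Hence $\T_P$ is a finite product of profinite local rings. Each $\cD_{P,\fm}$ is a nonzero direct summand of $\cD_P$, so it is free.

For $V\in\cV$, the space $\cD_P\otimes_\Lambda V$ is dual to $\Hom_H(V,\cC_P^\ord[1/p])$. By Lemma \ref{le:control}, the latter is a Hecke subquotient of $\Hom_J(W,\cC[1/p])$. Thus (R1) gives (H2). By Lemma \ref{le:density}(1), the systems of eigenvalues on these spaces embed the compact ring $\T_{P,\fm}$ into a product of finite extensions of $E$. By (R1), (R2) and the Chebotarev density theorem, their Galois representations glue to a determinant over $\T_{P,\fm}$. This makes $\T_{P,\fm}$ a quotient of a universal deformation ring. In particular, it is a quotient of some $\cO[[y_1,\dots,y_g]]$.

It remains to verify (H3). The generic fiber of $\Spf\T_{P,\fm}$ is a closed subspace of the open unit polydisc, which is a Stein space. So the functions in (R3) lift to $\cA_g$. By (R1), for every $\sigma$, the elementary symmetric polynomials in the numbers $\lambda_{\sigma,i}+n-i$ are therefore the values at $\theta(t)$ of fixed elements of $\cA_g$. For $\zeta\in\cZ$, the scalar $\zeta(V)$ is a fixed polynomial in these numbers, by Harish-Chandra's theorem. A polynomial ring is integral over its ring of symmetric polynomials, and (H3) follows.
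\end{proof}

\section{Normal forms}\label{ss:normal}

In this section, we show that the graded module of $D$ over $B$ is independent of the valuation when $s\ll a\ll1$. The case without the variables $y$ is close to results of \cite{ST03,Sor26}.

Let $(D,T)$ be a Hecke module. In this section only, $t_1,\dots,t_g$ are arbitrary elements of $\fm$. Let $I$ be the kernel of the surjection
\[
B^m\to D,\qquad\sum_\alpha y^\alpha f_\alpha\mapsto\sum_\alpha t^\alpha f_\alpha\quad(f_\alpha\in\Lambda^m).
\]
It is a closed right $B$-submodule. A \emph{monomial} is an element $y^\alpha z^\beta\be_j$ of $B^m$. We say that it \emph{divides} $y^{\alpha'}z^{\beta'}\be_j$ if $\alpha\leq\alpha'$ and $\beta\leq\beta'$ in every coordinate.

\begin{proposition}\label{pr:normal}
There are numbers $a,s_0>0$, finitely many elements $\gamma_i\in k[Y,Z]^m$, and a set $\Delta$ of monomials such that the following hold for $v=v_{a,s}$, whenever $0<s\leq s_0$.
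\begin{enumerate}
\item Every $f\in B^m$ is congruent modulo $I$ to a unique series $f^\natural$ supported on $\Delta$, and $v(f^\natural)\geq v(f)$.
\item The symbol of every nonzero element of $I$ lies in the $k[\varepsilon,Y,Z]$-span of the $\gamma_i$.
\item Every $\gamma_i|_{Y=0}$ maps to zero in $\gr(D/(\varpi,t_1,\dots,t_g)D)$.
\end{enumerate}
If $t_1,\dots,t_g$ is a regular sequence on $D/\varpi$, one can arrange that $\Delta=\{y^\alpha\mu\mid\alpha\in\Z_{\geq0}^g,\ \mu\in\Delta_0\}$ for a set $\Delta_0$ of monomials that do not involve $y$.
\end{proposition}

\begin{proof}
Call $(|\alpha|,w(\beta))$ the bidegree of $y^\alpha z^\beta\be_j$. Order the monomials lexicographically by bidegree, and break ties lexicographically in $(j,\alpha,\beta)$. This is a well-order, compatible with the addition of exponents. For $f\in B^m$ whose reduction $\ol f$ modulo $\varpi$ is nonzero, let $\lm(f)$ be the least monomial that occurs in $\ol f$. By Dickson's lemma, there are finitely many $f_i\in I$ such that $\lm(f)$ is divisible by some $\lm(f_i)$ for every $f\in I$ with $\ol f\neq0$. Let $\Delta$ be the set of monomials that are divisible by no $\lm(f_i)$.

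Let $(n_i,r_i)$ be the bidegree of $\lm(f_i)$. Let $\gamma_i$ be the part of $\ol f_i$ of this bidegree, written in the variables $Y,Z$. Choose first $a$ and then $s_0\leq1/2p$ such that
\[
a(n_i+1)<\val(\varpi),\qquad s_0r_i<a
\]
for all $i$. Every other term of $f_i$ has a coefficient divisible by $\varpi$, or has larger degree in $y$, or has the same degree in $y$ and larger weight. So $\gamma_i$ is the symbol of $f_i$ for every $s\leq s_0$.

By division in the commutative ring $k[\varepsilon,Y,Z]$, every homogeneous element of $k[\varepsilon,Y,Z]^m$ is a sum of homogeneous multiples of the $\gamma_i$ and a homogeneous remainder supported on $\Delta$. The division terminates, because it replaces a monomial by larger ones of the same bidegree, and these are finite in number. The set of values of $v$ on $B$ is closed and discrete, and $B$ is complete. So successive approximation gives, for every $f\in B^m$, an expression
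\begin{equation}\label{eq:division}
f=\sum_if_ih_i+f^\natural,\qquad v(f_i)+v(h_i)\geq v(f),\quad v(f^\natural)\geq v(f),
\end{equation}
with $h_i\in B$ and $f^\natural$ supported on $\Delta$.

No nonzero element of $I$ is supported on $\Delta$. Indeed, $D$ has no $\varpi$-torsion, so we may divide such an element by a power of $\varpi$ and assume that its reduction is nonzero. Its least monomial would then be divisible by some $\lm(f_i)$. This proves (1). It also shows that $f^\natural=0$ for $f\in I$, so \eqref{eq:division} gives (2). For (3), the element $\gamma_i|_{Y=0}$ is either zero or the symbol of $\ol f_i|_{y=0}$, and the latter maps to zero in $D/(\varpi,t)D$.

Suppose finally that $t$ is regular on $\ol D\coloneqq D/\varpi$. Take $f\in I$ with $\ol f=\sum y^\alpha\ol f_\alpha\neq0$, and let $r$ be its least degree in $y$. Then $\sum_{|\alpha|=r}t^\alpha\ol f_\alpha\in(t)^{r+1}\ol D$. A regular sequence is quasi-regular \cite[Theorem 16.2]{Mat89}, so for $|\alpha|=r$ we may write $\ol f_\alpha=\sum_jt_j\ol d_j$ with $d_j\in\Lambda^m$. The element $\sum_j(t_jd_j-y_jd_j)$ lies in $I$. If $\ol f_\alpha\neq0$, its least monomial is that of $\ol f_\alpha$. For a suitable $\alpha$, this monomial divides $\lm(f)$. Hence the $f_i$ can be chosen so that no $\lm(f_i)$ involves $y$, and then $\Delta$ has the required form.
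\end{proof}

\section{Symbols of central elements}\label{ss:symbols}

In this section, we bound the dimension of the special fiber of a Hecke module.

\begin{definition}\label{de:chain}
Two matrices $x,x'\in\Mat_n(\ol k)$ form a \emph{nilpotent pencil} if all their linear combinations are nilpotent. Write $x^{[p]}$ for the matrix obtained by raising every entry of $x$ to the $p$-th power. For $e,f\geq1$, let $\mathscr X(n,e,f)$ be the variety of tuples $(\xi_{q,\tau})$ in $\Mat_n(\ol k)$, indexed by $0\leq q<e$ and $\tau\in\Z/f$, with the following property: if we put
\[
\xi_{e,\tau}\coloneqq\xi_{0,\tau-1}^{[p]},
\]
then $\xi_{q,\tau}$ and $\xi_{q+1,\tau}$ form a nilpotent pencil for all $0\leq q<e$ and all $\tau$.
\end{definition}

\begin{proposition}\label{pr:fiber}
If the Hecke module $(D,T)$ satisfies Assumption \ref{as:hecke}, then $\dim D/\fm D\leq\nu$.
\end{proposition}

We begin with a computation. Fix a factor $\Mat_n(\cO_K)$ of $A$, and use the notation of Construction \ref{co:basis}. Let $(\omega_l^*)$ be the basis of $\cO_{K_0}$ dual to $(\omega_l)$ for the trace form. Index the embeddings $\tau$ of the residue field of $K$ into $k$ by $\Z/f$, in such a way that $\tau+1$ is the $p$-th power of $\tau$. Define matrices over $k[Z]$ by
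\begin{equation}\label{eq:xi}
\xi_{q,\tau}\coloneqq\Big(\sum_l\tau(\omega_l^*)Z_{q,l,u,u'}\Big)_{u,u'}.
\end{equation}
The matrix $(\tau(\omega_l^*))_{\tau,l}$ is invertible. So the entries of the $\xi_{q,\tau}$, for all factors of $A$, are linear coordinates on $\Spec k[Z]$.

For $\sigma\colon K\to E$, let $E_{uu',\sigma}$ be the matrix units of the $\sigma$-component of $\Mat_n(K)\otimes_{\Q_p}E$, regarded as elements of $\Dist(H)$. Let $\tau$ be the embedding induced by $\sigma$. For an integer $i=q+er$ with $0\leq q<e$ and $r\geq0$, put $\eta_i\coloneqq\xi_{q,\tau-r}^{[p^r]}$.

\begin{lemma}\label{le:symbol}
There are sequences $s_i\to0$ and $\mu_i\to-\infty$ such that, for large $i$ and $v=v_{a,s_i}$, we have $v(E_{uu',\sigma})\geq\mu_i$ and
\[
\big([E_{uu',\sigma}]_{\mu_i}\big)_{u,u'}=\kappa_i\eta_i+\kappa_{i+1}\eta_{i+1}.
\]
Here $\kappa_i$ and $\kappa_{i+1}$ are nonzero monomials in $k[\varepsilon^{\pm1}]$ of different degrees.
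\end{lemma}

\begin{proof}
Let $(\pi_q^*)_{0\leq q<e}$ be the basis of $K$ over $K_0$ dual to $(\pi^q)$ for the trace form. If $\mathrm P$ is the Eisenstein polynomial of $\pi$, then $\mathrm P'(\pi)\pi_q^*$ is the coefficient of $X^q$ in $\mathrm P(X)/(X-\pi)$. This coefficient is congruent to $\pi^{e-1-q}$ modulo $p$. So $\val(p^{-2}\pi_q^*)=C-q/e$, with $C$ independent of $q$.

The idempotent of $K\otimes_{\Q_p}E$ attached to $\sigma$ is $\sum_{q,l}\omega_l\pi^q\otimes\sigma(\omega_l^*\pi_q^*)$. Hence
\[
E_{uu',\sigma}=\sum_{q,l}\sigma(p^{-2}\pi_q^*)\sigma(\omega_l^*)\sum_{j\geq1}\frac{(-1)^{j-1}}{j}z_{q,l,u,u'}^j.
\]
Among the $j$ with $\val(j)=r$, the term with $j=p^r$ has strictly smallest valuation. With $i=q+er$, this valuation is
\[
C-i/e+sp^{i/e},
\]
a strictly convex function of $i$. For $s=s_i\coloneqq p^{-i/e}/(e(p^{1/e}-1))$, the minimum is attained exactly at $i$ and $i+1$, and its value $\mu_i$ tends to $-\infty$. The terms of index $i$ contribute a monomial in $\varepsilon$ of valuation $C-i/e$, multiplied by
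\[
\sum_l\tau(\omega_l^*)Z_{q,l,u,u'}^{p^r}.
\]
This sum is the $(u,u')$-entry of $\eta_i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:fiber}]
Apply Proposition \ref{pr:normal} to the generators $t_1,\dots,t_g$ of $T$. This fixes $a$. Fix a factor of $A$ and an embedding $\sigma$ as above. For $1\leq j\leq n$, let $c_j$ be the coefficient of degree $j$ in the characteristic polynomial of an $n\times n$ matrix, viewed as a polynomial in the entries. By symmetrization, there is $\zeta\in\cZ$ that equals $c_j((E_{uu',\sigma}))$, with the factors in any order, plus a polynomial of degree less than $j$ in the $E_{uu',\sigma}$.

Take $v=v_{a,s_i}$, and put $\Xi_i\coloneqq\kappa_i\eta_i+\kappa_{i+1}\eta_{i+1}$. Since $\mu_i\to-\infty$, the terms of lower degree are negligible for large $i$. So $v(\zeta)\geq j\mu_i$ and $[\zeta]_{j\mu_i}=c_j(\Xi_i)$.

Write $\Phi_\zeta=X^h+\sum_{r<h}\phi_r(y)X^r$. The numbers $v(\phi_r(y))$ depend on $a$ but not on $i$. Thus, for large $i$, the element $\Theta\coloneqq\Phi_\zeta(y;\zeta)$ of $B_v$ satisfies
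\[
v(\Theta)\geq hj\mu_i,\qquad[\Theta]_{hj\mu_i}=c_j(\Xi_i)^h.
\]
Let $\be$ be a standard basis vector. By Lemma \ref{le:density}(2),
\[
\be\,\Theta=\sum_{r<h}\big(\phi_r(y)-\phi_r(t)\big)\be\,\zeta^r.
\]
Each $(\phi_r(y)-\phi_r(t))\be$ is a convergent $E$-linear combination of the elements $y^\alpha\be-t^\alpha\be$ of $I$. So $\be\,\Theta$ lies in the closure of $I[1/p]$ in $B_v^m$, which is a right $B_v$-module. A nonzero element of this closure has the same symbol as any sufficiently close element of $I[1/p]$. By Proposition \ref{pr:normal}(2), the vector $c_j(\Xi_i)^h\be$ therefore lies in the $k[\varepsilon^{\pm1},Y,Z]$-span of the elements $\gamma$ given there. It does not involve $Y$. Setting $Y=0$ and using Proposition \ref{pr:normal}(3), we find that all coefficients of $c_j(\Xi_i)^h$, as a Laurent polynomial in $\varepsilon$, annihilate $\gr(D/\fm D)$.

Now evaluate at a $\ol k$-point of the support of $\gr(D/\fm D)$. For large $i$, we have $c_j(\Xi_i)=0$ for all $j$ and all $\varepsilon\in\ol k^\times$. The ratio $\kappa_{i+1}/\kappa_i$ takes every value in $\ol k^\times$, so $\eta_i$ and $\eta_{i+1}$ form a nilpotent pencil. Write $i=q+er$. In the notation of Definition \ref{de:chain},
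\[
\eta_i=\xi_{q,\tau-r}^{[p^r]},\qquad\eta_{i+1}=\xi_{q+1,\tau-r}^{[p^r]},
\]
including when $q=e-1$. Hence $\xi_{q,\tau-r}$ and $\xi_{q+1,\tau-r}$ form a nilpotent pencil. Letting $i$ and $\sigma$ vary, we see that the tuple \eqref{eq:xi} lies in $\mathscr X(n,e,f)$.

The support of $\gr(D/\fm D)$ is thus contained in the product of these varieties over the factors of $A$. By Theorem \ref{th:chain}, the product has dimension at most $\nu$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{ss:proof}

In this section, $(D,T)$ is a Hecke module that satisfies Assumption \ref{as:hecke}. We first choose the parameters, by an argument in the spirit of the flatness criterion of \cite{GN22}.

\begin{lemma}\label{le:regular}
There are $x_1,\dots,x_b\in\fm$ that form a regular sequence on $D/\varpi$, such that the quotient $D/(\varpi,x_1,\dots,x_b)D$ has dimension $\nu$.
\end{lemma}

\begin{proof}
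We construct the $x_i$ inductively, so that $Q_i\coloneqq D/(\varpi,x_1,\dots,x_i)D$ has projective dimension at most $i$ over $\Omega$, and $\dim Q_i\leq d-i$. This holds for $Q_0=\Omega^m$. Note that $Q_i\neq0$, by the topological Nakayama lemma.

Such a module $Q_i$ has no nonzero submodule $Q'$ of dimension less than $d-i$. Indeed, (D2) gives $\Ext^j(Q',\Omega)=0$ for $j\leq i$. Dimension shifting along a free resolution of $Q_i$ of length $i$ then gives $\Hom(Q',Q_i)=0$. In particular, $\dim Q_i=d-i$.

Suppose that $i<b$, so that $d-i>\nu$. Work modulo the modules of dimension less than $d-i$. There $Q_i$ has finite length by (D1), and $Q_i/\fm Q_i$ vanishes by Proposition \ref{pr:fiber}. Choose a maximal chain of $T$-stable subobjects of $Q_i$. On each graded piece, every element of $T$ acts by zero or invertibly, so the annihilator of the piece is a prime ideal. By prime avoidance, there is $x\in\fm$ outside all of these primes other than $\fm$.

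Consider the Fitting decomposition of $Q_i$ for $x$. The summand on which $x$ is nilpotent is $T$-stable, and all its graded pieces are killed by $\fm$. If it were nonzero, then $Q_i/\fm Q_i$ would be nonzero. So $x$ is invertible in the quotient category. This means that the kernel and the cokernel of $x$ on the module $Q_i$ have dimension less than $d-i$. The kernel is then zero by the second paragraph, and the cokernel has projective dimension at most $i+1$. We put $x_{i+1}\coloneqq x$.
\end{proof}

Take $u\in\Mat_m(\Lambda)$ that commutes with $T$, and put
\[
R\coloneqq T[u][1/p]\cap\Mat_m(\Lambda).
\]
Then $R/\varpi$ embeds into $\Mat_m(\Omega)$.

\begin{lemma}\label{le:count}
There is a constant $C$ such that, for every $j\geq0$, the image of $R$ in $\Mat_m(\Omega/\fn^{p^j})$ has dimension at most $Cp^{jb}$ over $k$.
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the space of $E$-valued polynomial functions on $H$ of degree at most $dp^j$ in the coordinates $(h-1)/p^2\in A\simeq\Z_p^d$. It is an algebraic representation of $M$ under right translation. Let $V_1,\dots,V_r$ be its distinct irreducible constituents. Their highest weights have entries between $0$ and $dp^j$. So $r=O(p^{j(b-\nu)})$, and $\dim V_i=O(p^{j\nu})$ by the Weyl dimension formula. Hence
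\[
\sum_i\dim V_i=O(p^{jb}).
\]
By (H1), there is $l$ such that every $V_i'\coloneqq V_i\otimes\chi^l$ lies in $\cV$. Let $\mathfrak a\subseteq\Lambda$ be the common annihilator of the $V_i'$.

By (H2), the space $(V_i')^m\otimes\ol E$ is a sum of eigenspaces for $T$. On each eigenspace, the algebra generated by the single operator $u$ has dimension at most that of the eigenspace. So the image of $R[1/p]$ in $\End((V_i')^m)$ has dimension at most $m\dim V_i$. The image of $R$ in $\Mat_m(\Lambda/\mathfrak a)$ is therefore a free $\cO$-module of rank at most $m\sum_i\dim V_i$.

It remains to show that $\mathfrak a$ maps to zero in $\Omega/\fn^{p^j}$. An element of $\mathfrak a$, viewed as a measure, kills $\chi^l\mathcal P$, and $\chi\equiv1$ modulo $\varpi$ on $H$. In our coordinates, $H/H_{j+2}$ is the set $(\Z/p^j)^d$. Every $k$-valued function on this set is the reduction of an $\cO$-linear combination of products of $d$ binomial coefficients, each of degree less than $p^j$. These products belong to $\mathcal P$. So $\mathfrak a$ maps to zero in $k[H/H_{j+2}]$. Finally, the kernel of $\Omega\to k[H/H_{j+2}]$ is generated by the elements $h^{p^j}-1=(h-1)^{p^j}$, which lie in $\fn^{p^j}$.
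\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Choose $x_1,\dots,x_b$ as in Lemma \ref{le:regular}. Apply Proposition \ref{pr:normal} to this regular sequence, and fix $s=s_0$.

For (1), the series supported on $\Delta$ form the module $\prod_{\mu\in\Delta_0}\cO[[y_1,\dots,y_b]]\mu$. By Proposition \ref{pr:normal}(1), it maps isomorphically onto $D$, with $y_i$ acting as $x_i$. Thus $D\simeq\prod_{\Delta_0}S$. Since $S$ is noetherian, such a product is flat.

For (2), put $\ol S\coloneqq S/\varpi$, with maximal ideal $(x)$. Let $\ell_\mu\colon D/\varpi\to\ol S$ be the coordinate indexed by $\mu=z^\beta\be_i\in\Delta_0$. An element of $(D/\varpi)\fn^r$ has a lift $f\in\Lambda^m$ with $v(f)\geq sr$. The inequality $v(f^\natural)\geq v(f)$ gives
\begin{equation}\label{eq:linear}
\ell_\mu\big((D/\varpi)\fn^r\big)\subseteq(x)^{\lceil c(r-w(\beta))\rceil}\quad\text{for }r\geq w(\beta),\qquad c\coloneqq s/a.
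\end{equation}
The constant $c$ does not depend on $\mu$.

Taking columns, we regard $R/\varpi$ as an $\ol S$-submodule of $(D/\varpi)^m$, which is a product of copies of $\ol S$. Suppose that it contains $\rho$ linearly independent elements. Then some $\rho$ of the coordinates define a map
\[
\ell\colon R/\varpi\to\ol S^{\,\rho}
\]
whose image contains $\phi\ol S^{\,\rho}$ for a nonzero $\phi\in\ol S$. By \eqref{eq:linear}, there are integers $r_j=cp^j+O(1)$ such that $\ell$ modulo $(x)^{r_j}$ factors through the image of $R$ in $\Mat_m(\Omega/\fn^{p^j})$. The image of $\phi\ol S^{\,\rho}$ modulo $(x)^{r_j}$ has dimension $(\rho/b!+o(1))r_j^b$. Letting $j\to\infty$ in Lemma \ref{le:count}, we obtain
\[
\rho\leq b!\,C/c^b.
\]
So $R/\varpi$ has finite rank over $\ol S$. Take $\rho$ equal to this rank. As $R/\varpi$ is torsion free, the map $\ell$ is then injective, and $R/\varpi$ is finitely generated over $\ol S$. Since $R$ is $\varpi$-adically separated, it is finitely generated over $S$ \cite[Theorem 8.4]{Mat89}. Hence so is its submodule $T[u]$, which is torsion free by (1). In particular, every minimal prime of $T$ meets $S$ trivially, and $T$ has pure dimension $\dim S=1+b$.

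For (3), the module $T\subseteq D^m$ is torsion free of finite rank over $S$. So there are finitely many $S$-linear maps $\ell_1,\dots,\ell_r\colon D\to S$ such that the only $t\in T$ with $\ell_i(t\be_j)=0$ for all $i,j$ is $t=0$. Let $D'$ be the image of the $T$-linear map
\[
D\to\Hom_S(T,S)^r,\qquad f\mapsto\big(t\mapsto\ell_i(tf)\big)_i.
\]
Then $D'$ is a finitely generated faithful $T$-module. By Nakayama's lemma, $D'\otimes_T\kappa(\fp)\neq0$ for every prime $\fp$. This is a quotient of $D\otimes_T\kappa(\fp)$.

For (4), part (2) shows that a power of $\fm$ lies in $(\varpi,x_1,\dots,x_b)T$. So $D/(\varpi,x_1,\dots,x_b)D$ has a finite filtration whose graded pieces are quotients of finite sums of copies of $D/\fm D$. By Lemma \ref{le:regular}, this gives $\dim D/\fm D\geq\nu$. The opposite inequality is Proposition \ref{pr:fiber}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:intro}]
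By Proposition \ref{pr:ordinary}, we may apply Theorem \ref{th:main} to $(\cD_{P,\fm},\T_{P,\fm})$. This gives Conjecture \ref{co:main} and parts (1), (2) and (4).

For (3), let $\fp$ be the kernel of the homomorphism. By Theorem \ref{th:main}(3), the finitely generated $\Lambda$-module $\cD_{P,\fm}/\fp\cD_{P,\fm}$ is nonzero after inverting $p$. Its maximal $\cO$-torsion free quotient is then a nonzero compact module, so it has a nonzero continuous map to $\cO$. By duality, $\cC_{P,\fm}^\ord[\fp]\neq0$. After inverting $p$, this is a vector space over the finite extension $\kappa(\fp)$ of $E$. After extending scalars to $E'$, it contains an eigenvector for the given embedding $\kappa(\fp)\to E'$.
\end{proof}

\section{Appendix: Chains of nilpotent pencils}

In this section, we bound the dimension of the variety in Definition \ref{de:chain}. All varieties are over $\ol k$. Put $\nu_n\coloneqq n(n-1)/2$.

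\begin{theorem}\label{th:chain}
For every prime $p$ and all $n,e,f\geq1$, we have $\dim\mathscr X(n,e,f)\leq ef\nu_n$.
\end{theorem}

In characteristic zero, the variety of nilpotent pencils is the nilpotent bicone of Charbonnel and Moreau \cite{CM09}, which has dimension $3\nu_n$. We need a refinement that holds in characteristic $p$ and keeps track of the two orbits. The proof is the argument of Laumon, Faltings and Ginzburg for the global nilpotent cone \cite{Lau88,Fal93,Gin01}, applied to the projective line with three marked points.

\begin{lemma}\label{le:pencil}
Let $O$ and $O'$ be nilpotent conjugacy classes in $\Mat_n(\ol k)$, and let $x\in O$. The variety of those $x'\in O'$ that form a nilpotent pencil with $x$ has dimension at most
\[
\nu_n+\tfrac12(\dim O'-\dim O).
\]
\end{lemma}

\begin{proof}
Let $\cB$ be the flag variety of $\GL_n$. By the trace form, $T^*\cB$ is the variety of pairs $(\mathfrak b,x)$ in which $x$ lies in the nilradical of the Borel subalgebra $\mathfrak b$. Let $\mathscr Y\subseteq(T^*\cB)^3$ be the locus of triples $(\mathfrak b_i,x_i)$ such that $x_1+x_2+x_3=0$, and $x_1,x_2$ form a nilpotent pencil. We claim that
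\begin{equation}\label{eq:isotropic}
\dim\mathscr Y\leq3\nu_n.
\end{equation}
Let $\mathscr S$ be a smooth dense open subset of an irreducible component of $\mathscr Y$, with its reduced structure. We show that, after shrinking $\mathscr S$, the Liouville form of $(T^*\cB)^3$ vanishes on it. Its differential then vanishes too. So the tangent spaces of $\mathscr S$ are isotropic in a symplectic space of dimension $6\nu_n$, which gives \eqref{eq:isotropic}.

Choose distinct points $a_1,a_2,a_3$ on the affine line with coordinate $z$, and put
\[
\vartheta\coloneqq\sum_{i=1}^3\frac{x_i\,dz}{z-a_i}.
\]
This is a matrix-valued differential form on $\mathscr S\times\mathbb P^1$, relative to $\mathscr S$. It has at most simple poles at the $a_i$, it is regular at infinity, and its values are nilpotent. Let $\mathscr K_j$ be the kernel of $\vartheta^j$ on the trivial bundle of rank $n$. The quotient by $\mathscr K_j$ is torsion free, so it is locally free outside a closed subset of codimension at least two. Such a subset does not dominate $\mathscr S$. After shrinking $\mathscr S$, the $\mathscr K_j$ therefore define a morphism
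\[
\phi\colon\mathscr S\times\mathbb P^1\to\mathcal F
\]
to a partial flag variety. Since $\vartheta$ lowers the filtration $\mathscr K_\bullet$, it takes values in the nilradical of its stabilizer, which is $\phi^*T^*\mathcal F$.

The group $\GL_n$ has finitely many orbits on $\mathcal F\times\cB$. Shrinking $\mathscr S$ again, we may assume that each of the three maps $s\mapsto(\phi(s,a_i),\mathfrak b_i)$ lands in a single orbit. The stabilizers are unit groups of algebras, hence smooth. So $\Mat_n(\ol k)$ surjects onto the tangent spaces of these orbits.

Take a tangent vector to $\mathscr S$ at a point $s$. For each $i$, choose $g_i\in\Mat_n(\ol k)$ that induces the corresponding first order variation of $(\phi(s,a_i),\mathfrak b_i)$. The value of the Liouville form on the vector is $\sum_i\tr(x_ig_i)$. On the other hand, the derivative of $\phi$ along the vector is a global section of $\phi(s,-)^*T\mathcal F$ on $\mathbb P^1$. Its pairing with $\vartheta$ is a rational differential whose only possible poles are the $a_i$, with residues $\tr(x_ig_i)$. Their sum vanishes by the residue theorem. This proves \eqref{eq:isotropic}.

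The Springer fiber over an element of $O$ has dimension $\nu_n-\frac12\dim O$, in every characteristic \cite{Spa76}. So the fiber of $\mathscr Y$ over a nilpotent pencil $(x_1,x_2)\in O\times O'$ has dimension at least $2\nu_n-\frac12(\dim O+\dim O')$. By \eqref{eq:isotropic}, the variety of such pencils has dimension at most $\nu_n+\frac12(\dim O+\dim O')$. Its projection to $O$ is equivariant, so we obtain the lemma by subtracting $\dim O$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:chain}]
Fix nilpotent classes $O_{q,\tau}$ for $0\leq q<e$ and $\tau\in\Z/f$, and put $O_{e,\tau}\coloneqq O_{0,\tau-1}$. There are finitely many choices, so it suffices to bound the locus $\mathscr X$ where $\xi_{q,\tau}\in O_{q,\tau}$ for all $q,\tau$. Note that $x\mapsto x^{[p]}$ preserves every nilpotent class.

Let $\mathscr C$ be the variety of tuples $(\xi_{q,\tau})\in\prod O_{q,\tau}$, indexed by $0\leq q\leq e$ and $\tau\in\Z/f$, in which $\xi_{q,\tau}$ and $\xi_{q+1,\tau}$ form a nilpotent pencil for $q<e$. Applying Lemma \ref{le:pencil} to each link, we get
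\[
\dim\mathscr C\leq\sum_\tau\Big(\dim O_{0,\tau}+e\nu_n+\tfrac12(\dim O_{e,\tau}-\dim O_{0,\tau})\Big)=ef\nu_n+r,
\]
where $r\coloneqq\sum_\tau\dim O_{0,\tau}=\sum_\tau\dim O_{e,\tau}$. The locus $\mathscr X$ is cut out in $\mathscr C$ by the equations $\xi_{e,\tau}=\xi_{0,\tau-1}^{[p]}$.

The group $\Gamma\coloneqq\GL_n^{\Z/f}$ acts on $\mathscr C$, with its factor $\tau$ conjugating all the $\xi_{q,\tau}$. The variety
\[
\mathscr I\coloneqq\{(g,\xi)\in\Gamma\times\mathscr C\mid g\xi\in\mathscr X\}
\]
is isomorphic to $\Gamma\times\mathscr X$. For a fixed $\xi$, the condition $g\xi\in\mathscr X$ says that, for every $\tau$, the element
\[
\mathrm L(g)_\tau\coloneqq\big(g_{\tau-1}^{[p]}\big)^{-1}g_\tau
\]
conjugates $\xi_{e,\tau}$ to $\xi_{0,\tau-1}^{[p]}$. Thus $\mathrm L(g)$ lies in a coset of a product of centralizers, which has dimension $\dim\Gamma-r$.

The Lang map $\mathrm L\colon\Gamma\to\Gamma$ has finite fibers. Indeed, if $\mathrm L(g)=\mathrm L(g')$, then $h=g'g^{-1}$ satisfies $h_\tau=h_{\tau-1}^{[p]}$, so all $h_\tau$ lie in $\GL_n(\mathbb F_{p^f})$. Hence the fibers of $\mathscr I\to\mathscr C$ have dimension at most $\dim\Gamma-r$. We conclude that
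\[
\dim\mathscr X=\dim\mathscr I-\dim\Gamma\leq\dim\mathscr C-r\leq ef\nu_n.\qedhere
\]
\end{proof}

\begin{thebibliography}{BHHMS23}

\bibitem[Ami64]{Ami64} Y.~Amice, \emph{Interpolation $p$-adique}, Bull. Soc. Math. France \textbf{92} (1964).

\bibitem[AB06]{AB06} K.~Ardakov and K.~A.~Brown, \emph{Ring-theoretic properties of Iwasawa algebras: a survey}, Doc. Math., Extra Vol. Coates (2006).

\bibitem[BD20]{BD20} C.~Breuil and Y.~Ding, \emph{Higher $\mathcal L$-invariants for $\GL_3(\Q_p)$ and local-global compatibility}, Camb. J. Math. \textbf{8} (2020).

\bibitem[BHHMS23]{BHHMS} C.~Breuil, F.~Herzig, Y.~Hu, S.~Morra, and B.~Schraen, \emph{Gelfand--Kirillov dimension and mod $p$ cohomology for $\GL_2$}, Invent. Math. \textbf{234} (2023).

\bibitem[CE12]{CE12} F.~Calegari and M.~Emerton, \emph{Completed cohomology---a survey}, London Math. Soc. Lecture Note Ser. \textbf{393}, 2012.

\bibitem[CM09]{CM09} J.-Y.~Charbonnel and A.~Moreau, \emph{Nilpotent bicone and characteristic submodule of a reductive Lie algebra}, Transform. Groups \textbf{14} (2009).

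\bibitem[Che11]{Che11} G.~Chenevier, \emph{On the infinite fern of Galois representations of unitary type}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{44} (2011).

\bibitem[Che14]{Che14} G.~Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, London Math. Soc. Lecture Note Ser. \textbf{414}, 2014.

\bibitem[CH13]{CH13} G.~Chenevier and M.~Harris, \emph{Construction of automorphic Galois representations, II}, Camb. J. Math. \textbf{1} (2013).

\bibitem[Din22]{Din22} Y.~Ding, \emph{$\GL_2(\Q_p)$-ordinary families and automorphy lifting}, Math. Z. (2022).

\bibitem[DPS23]{DPS23} G.~Dospinescu, V.~Pa\v{s}k\=unas, and B.~Schraen, \emph{Gelfand--Kirillov dimension and the $p$-adic Jacquet--Langlands correspondence}, J. Reine Angew. Math. \textbf{801} (2023).

\bibitem[DPS25]{DPS25} G.~Dospinescu, V.~Pa\v{s}k\=unas, and B.~Schraen, \emph{Infinitesimal characters in arithmetic families}, Selecta Math. (2025), arXiv:2012.01041.

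\bibitem[Eme10]{Eme10} M.~Emerton, \emph{Ordinary parts of admissible representations of $p$-adic reductive groups I}, Ast\'erisque \textbf{331} (2010).

\bibitem[Eme14]{Eme14} M.~Emerton, \emph{Completed cohomology and the $p$-adic Langlands program}, Proceedings of the ICM, Seoul, 2014.

\bibitem[EGH13]{EGH13} M.~Emerton, T.~Gee, and F.~Herzig, \emph{Weight cycling and Serre-type conjectures for unitary groups}, Duke Math. J. \textbf{162} (2013).

\bibitem[Fal93]{Fal93} G.~Faltings, \emph{Stable $G$-bundles and projective connections}, J. Algebraic Geom. \textbf{2} (1993).

\bibitem[Fu24]{Fu24} W.~Fu, \emph{Sharp bounds for multiplicities of Bianchi modular forms}, Ann. of Math. \textbf{200} (2024).

\bibitem[GN22]{GN22} T.~Gee and J.~Newton, \emph{Patching and the completed homology of locally symmetric spaces}, J. Inst. Math. Jussieu \textbf{21} (2022).

\bibitem[Ger19]{Ger19} D.~Geraghty, \emph{Modularity lifting theorems for ordinary Galois representations}, Math. Ann. \textbf{373} (2019).

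\bibitem[Gin01]{Gin01} V.~Ginzburg, \emph{The global nilpotent variety is Lagrangian}, Duke Math. J. \textbf{109} (2001).

\bibitem[GM98]{GM98} F.~Q.~Gouv\^ea and B.~Mazur, \emph{On the density of modular representations}, AMS/IP Stud. Adv. Math. \textbf{7}, 1998.

\bibitem[HMS22]{HMS22} E.~Hellmann, C.~M.~Margerin, and B.~Schraen, \emph{Density of automorphic points in deformation rings of polarized global Galois representations}, Duke Math. J. \textbf{171} (2022).

\bibitem[Hid86]{Hid86} H.~Hida, \emph{Iwasawa modules attached to congruences of cusp forms}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{19} (1986).

\bibitem[Lab11]{Lab11} J.-P.~Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in On the stabilization of the trace formula, International Press, 2011.

\bibitem[Lau88]{Lau88} G.~Laumon, \emph{Un analogue global du c\^one nilpotent}, Duke Math. J. \textbf{57} (1988).

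\bibitem[Loe23]{Loe23} D.~Loeffler, \emph{$P$-adic $L$-functions in universal deformation families}, Ann. Math. Qu\'e. \textbf{47} (2023).

\bibitem[Mar12]{Mar12} S.~Marshall, \emph{Bounds for the multiplicities of cohomological automorphic forms on $\GL_2$}, Ann. of Math. \textbf{175} (2012).

\bibitem[Mat89]{Mat89} H.~Matsumura, \emph{Commutative ring theory}, Cambridge University Press, 1989.

\bibitem[NT23]{NT23} J.~Newton and J.~A.~Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. \textbf{25} (2023).

\bibitem[Ope26]{OAI26} OpenAI, \emph{The dimension of the two-adic Hecke algebra at odd level}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem[Pan22]{Pan22} L.~Pan, \emph{The Fontaine--Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. \textbf{35} (2022).

\bibitem[PQ25]{PQ25} V.~Pa\v{s}k\=unas and J.~Quast, \emph{Infinitesimal characters and Lafforgue's pseudocharacters}, preprint, 2025.

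\bibitem[ST03]{ST03} P.~Schneider and J.~Teitelbaum, \emph{Algebras of $p$-adic distributions and admissible representations}, Invent. Math. \textbf{153} (2003).

\bibitem[Sor26]{Sor26} R.~Sorgdrager, \emph{Gelfand--Kirillov bound for $p$-adic Banach representations with infinitesimal character for $\GL_2$ and quaternion units}, arXiv:2602.08856.

\bibitem[Spa76]{Spa76} N.~Spaltenstein, \emph{The fixed point set of a unipotent transformation on the flag manifold}, Indag. Math. \textbf{38} (1976).

\bibitem[Ven02]{Ven02} O.~Venjakob, \emph{On the structure theory of the Iwasawa algebra of a $p$-adic Lie group}, J. Eur. Math. Soc. \textbf{4} (2002).

\bibitem[Zha25]{Zha25} X.~Zhang, \emph{Modular points and dimensions of Eisenstein deformation spaces}, arXiv:2512.21249.

\end{thebibliography}

\end{document}
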